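\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\dirac}{\boldsymbol{\delta}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\smallskip{\it Step #1.}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}

\begin{document}

\title[Forest fires with diffusing clusters]
{Forest fires with diffusing clusters:\\ the Airy profile in every dimension $d\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a conservative particle system on the $d$-dimensional discrete torus.
Clusters perform random walks and merge when they meet. Lightning hits each unit
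of mass at rate $\lambda$, and a cluster that is hit breaks into unit masses,
which are scattered around it. We describe the equilibrium of this
non-reversible system as $\lambda\to0$, at fixed density and uniformly in large
volumes. (I) In every dimension $d\geq2$, the large clusters form a Poisson
process, and their masses follow the Airy profile found by Bressaud and Fournier
for the mean-field forest-fire equations. The scale of the masses is
$\lambda^{-1/2}$ if $d\geq3$ and $(\lambda\log(1/\lambda))^{-1/2}$ if $d=2$, with
explicit constants. (II) If $d\geq3$, the critical power law holds over a
polynomial range of masses. (III) If $d=1$ and the density is small, the scale is
$\lambda^{-1/3}$ and the mean-field profile fails.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The forest-fire model}
In the model of Drossel-Schwabl \cite{ds}, trees grow at rate $1$ on the vacant
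sites of a lattice, lightning hits each tree at a small rate $\lambda$, and the
cluster of a tree that is hit is destroyed at once. It was proposed as a
mechanism for self-organized criticality. Since only large clusters burn, one
expects that, with no tuning other than $\lambda\ll1$, the equilibrium
concentration of clusters of mass $k$ has the form
\begin{equation}\label{ansatz}
\text{const}\cdot k^{-\alpha}f(k/M),\qquad\text{where } M\to\infty \text{ as }\lambda\to0 .
\end{equation}
The scales are known on $\zz$, see van den Berg-J\'arai \cite{vdbj} and
Bressaud-Fournier \cite{bf1}. In the plane, the results of
Kiss-Manolescu-Sidoravicius \cite{kms} show that the simplest heuristics are
misleading.

\subsection{The mean-field model}
Bressaud and Fournier \cite{bf} established a law of type (\ref{ansatz}) for a
system of coagulation-fragmentation equations, in which clusters merge at a rate
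independent of their masses and break into unit masses at a rate essentially
proportional to their mass. Let $0>a_1>a_2>\dots$ be the zeroes of the Airy
function ${\rm Ai}$, and let $-a\simeq-1.019$ be the largest zero of
${\rm Ai}'$. When fires become rare, their rescaled equilibrium converges to the
{\it Airy profile}
\begin{equation}\label{airy}
c(x)=\frac1a\sum_{j\geq1}e^{(a+a_j)x},\qquad x>0 .
\end{equation}
It behaves like $(2a\sqrt\pi)^{-1}x^{-3/2}$ near $0$ and decays exponentially at
infinity.

\subsection{A model with diffusing clusters}
We consider the following spatial system. Each site of a large torus carries a
number of {\it atoms}, which form a {\it cluster}. Each cluster jumps at rate $1$
to a neighboring site and merges with the cluster it finds there. Each atom is
struck by lightning at rate $\lambda$. The cluster of a struck atom
{\it explodes}: its $k$ atoms are scattered independently around its position,
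typically over a region of volume of order $k$. Mass is conserved, and there is
no source, no reservoir and no global mixing.

\subsection{Motivation}
The equations of \cite{bf} assume that merging clusters are independent. As
explained there, this is false for the forest-fire model on $\zz$, because the
debris of a fire lie next to each other, and the two models turn out to have
different scales. This leaves open whether the Airy profile, or any law of type
(\ref{ansatz}) with an identified scaling function, describes a
finite-dimensional system in which fires act locally.

Three things stand in the way. The invariant law of our system is not explicit.
The supply of small clusters is not given in advance, but comes in bursts
produced by the system itself. Finally, an equilibrium in arbitrarily large volume
is not controlled by a limit theorem on bounded time intervals: one has to
exclude that the fires organize into waves, oscillations or spatial patterns.

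\subsection{Summary of the main results}
Let $\rho$ be the number of atoms per site.

\smallskip
(I) For $d\geq2$ and any $\rho>0$, we prove that the equilibrium size-biased mass
distribution, rescaled by an explicit $M$, converges to $xc(x)dx$. The positions
and masses of the large clusters converge to a Poisson process. The result is
universal, in that it does not depend on the details of the scattering.

\smallskip
(II) For $d\geq3$, the concentration of clusters of mass at least $k$ is of order
$(Mk)^{-1/2}$ throughout the range $M^{2/d}\leq k\leq M$.

\smallskip
(III) For $d=1$ and small $\rho$, masses are of order $\lambda^{-1/3}$ and no
limit law is a dilation of the Airy profile. So the condition $d\geq2$ in (I)
cannot be removed.

\subsection{Comments}
(a) Self-organized criticality has been proved for several models without
geometry: besides \cite{bf}, see R\'ath-T\'oth \cite{rt}, Crane \cite{cr} and
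Kyprianou-Pagett-Rogers \cite{kpr}. On the lattice, power laws are known for
coalescing walks fed by an independent source, see Takayasu-Nishikawa-Tasaki
\cite{tnt}. That system has no feedback and no cutoff.

\smallskip
(b) Conservative lattice models of diffusion, coalescence and break-up have a
long history in physics, where a recurring question is in which dimensions their
steady states obey mean-field theory. See Family-Meakin-Deutch \cite{fmd} for
binary break-up and Majumdar-Krishnamurthy-Barma \cite{mkb} for the emission of
single atoms. Points (I) and (III) address this question for the forest-fire
rule. Rajesh and Majumdar \cite{rm} noticed that the equations for two-point mass
correlations close in the model of \cite{mkb}. They do not close here, but Lemma
\ref{pair} is in the same spirit.

\smallskip
(c) Smoluchowski's equation was derived from diffusing particles by Lang-Nguyen
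\cite{ln} and Hammond-Rezakhanlou \cite{hr2,hr}. These works concern pure
coagulation, started from dilute independent data and observed on a time scale
where each particle has a bounded number of collisions. Here the density is
fixed, and both dilution and independence have to be proved for the invariant law.
The shortest route would use convergence to equilibrium for the limit equation,
but without detailed balance the results we know of are perturbative and spatially
homogeneous, see Fournier-Mischler \cite{fm} and Bhattacharya-Throm \cite{bt}.

\smallskip
(d) The proof of (I) has three main ingredients. First, the stationary equation
for pairs of atoms says that a certain positive measure on the torus is uniform.
This gives bounds on moments and correlations with sharp constants. Second,
atoms meet as often as they are separated. The sharp constants show that the
meetings of unburnt atoms already account for almost all of them, so that the
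debris of recent fires can be neglected without being described. Third,
stationarity gives an inequality for the random local mass distribution, and a
Fourier argument shows that the Airy profile is its only solution.

\smallskip
(e) We borrow the negative correlation of coalescing walks from Arratia \cite{ar}
and van den Berg-Kesten \cite{vdbk}, and a density bound from Bramson-Griffeath
\cite{bg}. Short proofs are included. Step 4 of Proposition \ref{onestep} plays the
role of the two-block estimate of \cite{gpv}. Norms of iterated tails, such as the
one in Lemma \ref{rigid}, were used for the constant coagulation kernel by
Ca\~nizo-Mischler-Mouhot \cite{cmm}.

\smallskip
(f) The motion of the clusters is essential to our arguments, and we prove
nothing about the Drossel-Schwabl model itself. We also do not study the
genealogy of a large cluster, which we expect to converge to the pruned continuum
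random tree of \cite{bf}.

\subsection{Outline of the paper}
The theorems are stated in Section \ref{s2}. Section \ref{s3} collects facts about
random walks, and Section \ref{s4} contains the moment estimates. In Section
\ref{s5} we expand the stationary dynamics over a short time interval. Point (I)
is proved in Section \ref{s6}, and points (II) and (III) in Section \ref{s7}.

\section{Precise statements of the results}\label{s2}

Let $(S_t)_{t\geq0}$ be the simple random walk on $\zz^d$ with jump rate $1$,
started at $0$, and let $\Delta$ be its generator. Put
$g(t)=\int_0^t\Pr(S_u=0)du$. As $t\to\infty$, we have $g(t)\sim\sqrt{2t/\pi}$ if
$d=1$ and $g(t)\sim\pi^{-1}\log t$ if $d=2$, while $g(\infty)<\infty$ if $d\geq3$.
For these and other standard estimates, see \cite{ll}.

The scattering is described by a sequence $(\zeta_k)_{k\geq1}$ of integrable
stopping times of $S$. We set
\[
r_k(v)=\E\int_0^{\zeta_k}\un_{\{S_t=v\}}dt,\qquad
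\bar\zeta_k=\E\zeta_k=\sum_{v\in\zz^d} r_k(v),
\]
and $r_0=0$, $\bar\zeta_0=0$.

\begin{defin}\label{model}
Let $L\geq3$, $\Lambda=(\zz/L\zz)^d$ and $N=L^d$. Let $\lambda,\rho>0$ with
$\rho N\in\nn$. The {\rm forest-fire process with diffusing clusters} is the Markov
chain on $\{m\in\zz_+^\Lambda:\sum_zm_z=\rho N\}$ with the following transitions
at each site $z$.

(i) At rate $1$, all the $m_z$ atoms at $z$ move together to a uniformly chosen
neighbor of $z$.

(ii) At rate $\lambda m_z$, each atom at $z$ is displaced by an independent copy of
$S_{\zeta_k}$ (modulo $L$), where $k=m_z$.
\end{defin}

From any state, the jumps (i) can bring all the mass to the origin. Hence the
chain has a unique invariant law, and this law is translation invariant.
{\it Throughout the paper, $m=(m_z)_{z\in\Lambda}$ has this law.}

For $d\geq2$ we assume that
\begin{equation}\tag{H}
\lim_{k\to\infty}\frac{\bar\zeta_k}{kg(k)}=0\qquad\text{and}\qquad
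\liminf_{k\to\infty}\frac{r_k(0)}{g(k)}\geq1 .
\end{equation}
In all dimensions $d\geq2$, this holds for $\zeta_k=k^{2/d}$ and for the exit time
of the ball of radius $k^{1/d}$. If $d\geq3$, it holds as soon as
$\zeta_k\to\infty$ in probability and $\bar\zeta_k=o(k)$.
The scales of mass and time are defined by
\begin{equation}\label{scales}
G=g(\lambda^{-1/2}),\qquad M=\sqrt{\frac{\rho}{a\lambda G}},\qquad
T=\frac1{\lambda M},\qquad\text{so that}\quad\frac{\rho T}{G}=aM .
\end{equation}
We fix $d$ and $(\zeta_k)$, and take limits along an arbitrary sequence of
parameters $(\lambda,\rho,L)$ such that
\begin{equation}\tag{R}
\lambda\to0,\qquad\rho\to\rho_0\in(0,\infty),\qquad N/M\to\infty .
\end{equation}
The last condition only says that the torus holds enough mass for many clusters
of mass $M$. There is no upper bound on $N$, so one may in particular let
$L\to\infty$ before $\lambda\to0$.

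\begin{theo}\label{main}
Let $d\geq2$ and assume {\rm(H)} and {\rm(R)}.

(i) For every $\phi\in C([0,\infty))$ with at most quadratic growth,
\[
\frac1{\rho N}\sum_{z\in\Lambda}m_z\,\phi(m_z/M)\longrightarrow
\int_0^\infty\phi(x)\,xc(x)dx\qquad\text{in }L^1 .
\]
In particular $\E m_0^2\sim\rho M/a$, $\E m_0^3\sim2a\rho M^2$ and, for all $x>0$,
\[
\Pr(m_0\geq xM)\sim\frac\rho M\int_x^\infty c(y)dy .
\]

(ii) Identify $\Lambda$ with $\zz^d\cap(-L/2,L/2]^d$ and put $R=(M/\rho)^{1/d}$. The
point process $\{(z/R,m_z/M):m_z>0\}$ converges in law, for the vague topology on
$\rr^d\times(0,\infty)$, to the Poisson process with intensity $dz\,c(x)dx$.
\end{theo}

Since $\int_x^\infty c\sim(a\sqrt{\pi x})^{-1}$ as $x\to0$, this is the integrated
form of (\ref{ansatz}) with $\alpha=3/2$. The next result follows the power law far
below the cutoff.

\begin{theo}\label{power}
Let $d\geq3$ and $\zeta_k=k^{2/d}$. Assume {\rm(R)} and $N\geq M^2$. There are
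constants $0<\kappa<C$ such that, eventually along the sequence,
\[
\frac{\kappa}{\sqrt{Mk}}\leq\Pr(m_0\geq k)\leq\frac{C}{\sqrt{Mk}}
\qquad\text{for all } k\in[M^{2/d},M].
\]
\end{theo}

The same kind of scattering leads to a different behavior on the line.

\begin{theo}\label{line}
Let $d=1$, $\zeta_k=bk^2$ with $b>0$, and $M_1=\lambda^{-1/3}$. Assume that
$\lambda\to0$, $L\geq M_1$ and $\rho\to\rho_0>0$, with $2\pi b\rho_0^2<1$. There is a
constant $C$ such that, eventually along the sequence,
\[
\E m_0^4\leq CM_1^3\qquad\text{and}\qquad
\E\big[m_0\un_{\{m_0\leq xM_1\}}\big]\leq Cx^{2/3}\quad\text{for all }x\in(0,1].
\]
Thus the size-biased laws of $m_0/M_1$ are tight in $(0,\infty)$, and none of
their limit points is a dilation of $xc(x)dx$.
\end{theo}

We need the following facts from \cite[Theorem 4, Lemmas 9 and 11]{bf}. The
measure $\mu_*(dx)=xc(x)dx$ is a probability measure with first moment $1/a$ and
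second moment $2a$, the behavior of $c$ near $0$ is as stated after (\ref{airy}),
and
\begin{equation}\label{riccati}
\ell_*(q):=\int_0^\infty(1-e^{-qx})c(x)dx\quad\text{solves}\quad
\ell_*'(q)=1-\frac qa+a\ell_*(q)^2\quad(q\geq0).
\end{equation}

Below, $C$ and $\kappa$ denote positive constants that may depend on $d$, $\rho_0$,
$(\zeta_k)$ and the test functions. They do not depend on $\lambda$, on $L$, or on
the auxiliary parameters $\delta$ and $\varepsilon$, unless this is shown by a
subscript. We discard finitely many terms of the sequence when needed.

\section{Coalescing random walks}\label{s3}

Let $p_t$ and $P_t$ be the kernel and the semigroup of the walk on $\Lambda$. We will
use the standard bound
\begin{equation}\label{grad}
\|p_t-p_t(\cdot+v)\|_{\ell^1}\leq C|v|/\sqrt t,\qquad\text{whence}\quad
\|p_{t+u}-p_t\|_{\ell^1}\leq C\sqrt{u/t},
\end{equation}
which passes from $\zz^d$ to $\Lambda$ by projection. Let $h_\tau(z)$ be the
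probability that two independent walks on $\Lambda$ started at $0$ and $z$ meet
during $[0,\tau]$. Put $H_\tau=\sum_zh_\tau(z)$, and $\gamma(\tau)=1-h_\tau(e)$ for
a neighbor $e$ of $0$. Define a measure on $[0,\tau]$ by
\[
\nu_\tau(dt)=2\gamma(\tau-t)dt+\dirac_\tau(dt),
\]
where $\dirac$ denotes a Dirac mass.

\begin{lem}\label{walk}
(i) For two independent walks started at $x$ and $y$, the probability that they meet
during $[0,\tau]$, and are together for the last time in $[0,\tau]$ at the site $z$
and at a time in $dt$, is $p_t(z-x)p_t(z-y)\nu_\tau(dt)$. Moreover,
\[
h_\tau(z)=\int p_{2t}(z)\nu_\tau(dt),\qquad H_\tau=\nu_\tau([0,\tau])\leq1+2\tau,
\qquad\gamma(\tau)\leq\frac1{g(2\tau)},
\]
and $\nu_\tau([0,\delta\tau])\leq\delta H_\tau$ for all $\delta\in(0,1)$.

(ii) Let $d\geq2$ and assume {\rm(R)}. For each $r>0$, we have $Mp_{rT}(0)\to0$ and
$\rho H_{rT}\sim2arM$.
\end{lem}

\begin{proof}
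(i) Two walks on the same site separate at rate $2$, and then stay apart for a time
$\tau-t$ with probability $\gamma(\tau-t)$. The atom of $\nu_\tau$ accounts for walks
that are together at time $\tau$. This proves the first claim, and the formulas for
$h_\tau$ and $H_\tau$ follow by summation. Since $\gamma$ is nonincreasing and
$p_t(0)\geq\Pr(S_t=0)$, we get $1=h_\tau(0)\geq\gamma(\tau)g(2\tau)$. The last claim
holds because $t\mapsto\gamma(\tau-t)$ is nondecreasing.

(ii) The coordinates of $S_t$ are independent, with a symmetric unimodal law. So each
of them lies in $L\zz\setminus\{0\}$ with probability at most $1/L$, and for every
$\eta>0$,
\begin{equation}\label{heat}
p_t(0)\leq\big(\Pr(S_t=0)^{1/d}+1/L\big)^d\leq(1+\eta)\Pr(S_t=0)+C_\eta/N .
\end{equation}
Thus $Mp_{rT}(0)\leq C_r(MT^{-d/2}+M/N)$, which tends to $0$ since $M/T=\rho/(aG)$
and $G\to\infty$ when $d=2$. Next, $M$ and $T$ equal $\lambda^{-1/2}$ up to logarithmic
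factors, so that
\begin{equation}\label{slow}
g(rM)\sim g(rT)\sim G\qquad\text{for all }r>0 .
\end{equation}
Let $\tau=rT$. By (i) and the slow variation of $g$,
$H_\tau\leq1+2\int_0^\tau\min\{1,1/g(2t)\}dt\sim2\tau/G$. By the strong Markov
property and (\ref{heat}),
\[
\tau=\sum_z\int_0^\tau p_{2t}(z)dt\leq H_\tau\int_0^\tau p_{2t}(0)dt
\leq H_\tau\Big(\frac{1+\eta}2g(2\tau)+\frac{C_\eta\tau}N\Big),
\]
and $\tau/N=o(G)$ by (R). Hence $H_\tau\sim2\tau/G$, and we conclude with
(\ref{scales}).
\end{proof}

We build the stationary process $(m(t))_{t\geq0}$, with $m(0)=m$ and with labelled
atoms, from three families that are independent of each other and of $m$. Each
oriented edge $(x,y)$ carries a Poisson process of {\it arrows} of rate $1/(2d)$, at
which all the atoms at $x$ move to $y$. Each atom carries a Poisson process of
{\it strikes} of rate $\lambda$. Explosions use independent copies of $S$.

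Let $X_x(t)$ be the position at time $t$ of the path that starts at $x$ and follows the
arrows. These paths are coalescing random walks, which we call the {\it flow}. Put
$V_z(t)=\{x:X_x(t)=z\}$.

\begin{lem}\label{flow}
(i) For disjoint sets $A_1,\dots,A_j\subset\Lambda$ and distinct sites
$u_1,\dots,u_j$,
\[
\Pr\big(A_i\subset V_{u_i}(t)\text{ for all }i\big)\leq\prod_i\Pr\big(A_i\subset V_{u_i}(t)\big).
\]

(ii) $\E|V_0(t)|=1$, $\E|V_0(t)|^2=H_t$ and $\E|V_0(t)|^3\leq6H_t^2$.

(iii) If $\Psi$ is a nondecreasing function on subsets of $\Lambda$ and $z\neq z'$, the
covariance of $\Psi(V_z(t))$ and $\Psi(V_{z'}(t))$ is nonpositive.

(iv) $\Pr(V_0(t)\neq\emptyset)$ is at most $C/\sqrt t+1/N$ if $d=1$, and at most
$C(1/t+1/N)$ if $d\geq3$.
\end{lem}

\begin{proof}
(i) The paths issued from $A_1,\dots,A_j$ can be coupled with $j$ independent flows
until two paths from different sets meet. On the event in question this does not
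happen by time $t$.

(ii) The two equalities follow from translation invariance. Likewise
$\E|V_0(t)|^3=N^{-1}\sum_{x,y,z}\Pr(X_x(t)=X_y(t)=X_z(t))$. Build the three paths from
independent walks, discarding one walk at each coalescence. If all three paths have
merged, one of the walks has been met by both others. Summing over the starting
points gives $\E|V_0(t)|^3\leq3\E[R_1R_2]$, where each $R_i$ is the number of sites
visited before time $t$ by the difference of two independent walks. We have
$\E R_i=H_t$ and, by the strong Markov property, $\E R_i^2\leq2H_t^2$. Apply the
Cauchy-Schwarz inequality.

(iii) For $u\in[0,t]$, let $A_u$ (resp. $A'_u$) be the set of sites at time $t-u$ from
which the arrows lead to $z$ (resp. $z'$) at time $t$. These sets are disjoint. Each is
a Markov chain in the filtration of the reversed arrows, and depends monotonically on
its initial state. The martingales of $\Psi(A_t)$ and $\Psi(A'_t)$ in this filtration
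are thus $\Psi_u(A_u)$ and $\Psi_u(A'_u)$, for some nondecreasing functions $\Psi_u$.
An arrow $(x,y)$ can only change the membership of $x$, and $x$ can neither join both
sets nor leave both sets. So the product of the jumps of the two martingales is always
nonpositive, and so is their covariance.

(iv) Note that $n(t)=\Pr(V_0(t)\neq\emptyset)$ is the expected number of distinct paths
per site. If $d=1$, there are at most $1+\#\{x:X_x(t)\neq X_{x+1}(t)\}$ distinct paths.
So $n(t)\leq1/N+\gamma(t)$, and we use Lemma \ref{walk}-(i).

For $d\geq3$ we follow \cite{bg}. If $n=n(t)\geq C/N$, cut $\Lambda$ into at most $nN/2$
boxes of diameter at most $Cn^{-1/d}$, and pair off the paths within each box. This
gives on average at least $nN/4$ disjoint pairs. Each pair merges within time
$n^{-2/d}$ with probability at least $\kappa n^{1-2/d}$. Hence $1/n(\cdot)$ increases by
at least $\kappa n^{-2/d}/4$ during a time $n^{-2/d}\leq1/n$. Iterating gives the claim.
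\end{proof}

\section{Moment estimates}\label{s4}

The first lemma holds in every dimension and does not use (H) or (R).

\begin{lem}\label{pair}
Put $\Theta=\rho^2+\rho\lambda\E[m_0^2\bar\zeta_{m_0}]$. Then
\[
\lambda\E\big[m_0^2(m_0-1)r_{m_0}(0)\big]\leq2\Theta\qquad\text{and}\qquad
\E[m_0m_z]\leq\Theta\quad\text{for all }z\neq0 .
\]
\end{lem}

\begin{proof}
We view functions on $\Lambda$ as periodic functions on $\zz^d$. Let $\Phi$ be an even
function on $\Lambda$. We apply the generator to $\sum_{x,y}m_xm_y\Phi(x-y)$.

The jumps of the cluster at $0$ contribute $2\sum_{z\neq0}m_0m_z\Delta\Phi(z)$. Suppose
that this cluster has mass $k$ and explodes. By Dynkin's formula,
\[
\E\,\Phi(y+S_{\zeta_k})-\Phi(y)=\sum_vr_k(v)\Delta\Phi(y+v).
\]
We use this once for the $2km_z$ ordered pairs made of a fragment and an atom at
$z\neq0$, and twice for the $k(k-1)$ ordered pairs of distinct fragments. By
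stationarity and translation invariance, we obtain $\Gamma(\Delta\Phi)=0$, where
$\Gamma$ is the {\it nonnegative} measure on $\Lambda$ defined by
\begin{align*}
\Gamma(f)={}&2\sum_{z\neq0}\E[m_0m_z]f(z)
+2\lambda\sum_{z\neq0}\E\Big[m_0^2m_z\sum_vr_{m_0}(v)f(v-z)\Big]\\
&+\lambda\E\Big[m_0^2(m_0-1)\sum_vr_{m_0}(v)\Big(f(v)+\sum_w\pi_{m_0}(w)f(v-w)\Big)\Big],
\end{align*}
and $\pi_k$ is the law of $S_{\zeta_k}$.

Every even function on $\Lambda$ with sum zero is $\Delta\Phi$ for some even $\Phi$.
Consequently, $\Gamma(f)=\Gamma(1)/N$ for every even $f$ with sum $1$. Since
$\sum_{z\neq0}m_z=\rho N-m_0$,
\[
\Gamma(1)=2\E[m_0(\rho N-m_0)]+2\lambda(\rho N-1)\E[m_0^2\bar\zeta_{m_0}]\leq2N\Theta .
\]
For the first bound, take $f=\un_{\{0\}}$ and keep only the last term of $\Gamma(f)$.
For the second, take $f=(\un_{\{z\}}+\un_{\{-z\}})/2$ and keep only the first term.
\end{proof}

From now on, except in the proof of Theorem \ref{line}, we assume $d\geq2$, (H) and (R).

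\begin{lem}\label{mom}
(i) $\sup_{z\neq0}\E[m_0m_z]\leq\rho^2+o(1)$.

(ii) $\E m_0^3\leq(2a+o(1))\rho M^2$ and $\E m_0^2\leq CM$.

(iii) For each $r>0$, $\E[(P_{rT}m(0)-\rho)^2]\to0$, where $P_{rT}m(0)=\sum_zp_{rT}(z)m_z$.
\end{lem}

\begin{proof}
Let $A=\lambda\E[m_0^3g(m_0)]$ and $\eta>0$. By (H), for all large $k$ we have
$(k-1)r_k(0)\geq(1-\eta)kg(k)$ and $\bar\zeta_k\leq\eta kg(k)$. Lemma \ref{pair} then gives
\[
(1-\eta)A-C_\eta\lambda\leq2\Theta\leq2\rho^2+2\rho\eta A+C_\eta\lambda .
\]
As $\eta$ is arbitrary, $A\leq2\rho^2+o(1)$ and $\Theta=\rho^2+o(1)$. This proves (i).

Splitting according to whether $m_0\geq\eta M$, we get
$\E m_0^3\leq A/(\lambda g(\eta M))+\eta^2M^2\rho$. The first bound in (ii) follows from
(\ref{slow}) and $2\rho^2/(\lambda G)=2a\rho M^2$. The second follows from
$(\E m_0^2)^2\leq\rho\,\E m_0^3$.

Finally, the variance in (iii) equals $\sum_zp_{2rT}(z)\E[m_0m_z]-\rho^2$, which is at
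most $o(1)+CMp_{2rT}(0)=o(1)$.
\end{proof}

We now count some events in the stationary process on a time interval $[0,\tau]$. An
atom is {\it burnt} if it takes part in an explosion during this interval, and
{\it intact} otherwise. Intact atoms follow the flow.

An ordered pair of distinct atoms has a {\it meeting} each time its two atoms come to
share a site. By convention, an explosion first separates all the pairs of the cluster,
so that two fragments landing on the same site have a meeting. An atom $i$ is
{\it burnt by contact} if, at some time $t\leq\tau$, an atom $j\neq i$ on the same site
is struck, and $(i,j)$ has had a meeting during $(0,t)$.

By the {\it density} of a family of objects we mean their expected number divided by $N$.
If the objects are assigned to sites in a translation invariant way, this is also the
expected number assigned to any given site.

\begin{lem}\label{count}
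Let $\tau>0$. The density of burnt atoms is at most $\lambda\tau\E m_0^2$. The density of
meetings is $B=\lambda\tau\E[m_0^2(m_0-1)]$. The density of atoms burnt by contact is at
most $\lambda\tau B$. For $\tau=\delta T$, these three densities are respectively at most
\[
C\delta,\qquad(2a+o(1))\rho\delta M,\qquad C\delta^2,
\]
uniformly in $\delta>0$.
\end{lem}

\begin{proof}
A cluster of mass $k$ explodes at rate $\lambda k$, which burns $k$ atoms and separates
$k(k-1)$ ordered pairs. The expected number of pairs sharing a site is constant in time,
so meetings and separations have the same density. At any time, the number of pairs
$(i,j)$ that have had a meeting is at most the total number of meetings, and $j$ is
struck at rate $\lambda$. This proves the first three claims, in every dimension. For the
last one, use $\lambda\tau=\delta/M$ and Lemma \ref{mom}-(ii).
\end{proof}

\section{The dynamics on a short time interval}\label{s5}

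In this section we fix $\delta\in(0,1)$ and put $\tau=\delta T$, $s=\delta^2T$ and
$V=V_0(\tau)$. We write $A\lesssim A'$ for $\limsup A\leq CA'$, the upper limit being
taken along (R). By Lemma \ref{walk}, $H_\tau/M\lesssim\delta$ and $H_s/M\lesssim\delta^2$.

\subsection{Collisions are binary}
Let $\cP$ be the set of ordered pairs of distinct sites of $V$, and let $\varrho=P_sm$.
Call $(x,y)\in\cP$ {\it good} if $X_x(s)\neq X_y(s)$ and if $\varrho\leq2\rho$ at both of
these sites. Let $\cG$ be the set of good pairs.

\begin{lem}\label{binary}
We have
\begin{gather}
2a\rho\delta-\frac1M\E\sum_{\cP}m_xm_y\lesssim\delta^2,\qquad
\frac1M\E\sum_{\cP\setminus\cG}m_xm_y\lesssim\delta^2,\label{b1}\\
\frac1{M^2}\E\sum_{\cG}m_xm_y^2\lesssim\delta,\qquad
\frac1{M^2}\E\sum_{\cG}m_xm_y\sum_{z\in V\setminus\{x,y\}}m_z\lesssim\delta^2 .\label{b2}
\end{gather}
\end{lem}

\begin{proof}
\step{1} Since $m$ is independent of the flow,
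\[
\E\sum_\cP m_xm_y=\sum_{z\neq0}\E[m_0m_z]h_\tau(z)
=\int\nu_\tau(dt)\sum_{z\neq0}p_{2t}(z)\E[m_0m_z].
\]
The last sum equals $\E[(\sum_zp_t(z)m_z)^2]-p_{2t}(0)\E m_0^2$. For $t\geq s$, it is at
least $\rho^2-CMp_{2s}(0)=\rho^2-o(1)$. As $\nu_\tau([s,\tau])\geq(1-\delta)H_\tau$, the
first bound in (\ref{b1}) follows from Lemma \ref{walk}-(ii).

\step{2} Let $V'$ be the set of sites at time $s$ from which the arrows lead to $0$ at
time $\tau$. It is independent of $m$ and of the flow before time $s$, and has the law of
$V_0(\tau-s)$. For each site $v$, by Lemma \ref{mom}-(i),
\begin{equation}\label{early}
\E\sum_{x\neq y}m_xm_y\un_{\{X_x(s)=X_y(s)=v\}}\leq CH_s .
\end{equation}
Since $\E|V'|=1$, the pairs of $\cP$ that have merged by time $s$ contribute at most
$CH_s$ to $\E\sum_{\cP\setminus\cG}m_xm_y$. By Lemma \ref{flow}-(i) and (ii), the other
pairs contribute at most
\[
2\sum_{u\neq v}\Pr(u,v\in V')\,\E\big[\varrho(u)\un_{\{\varrho(u)>2\rho\}}\varrho(v)\big]
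\leq4H_\tau\|\varrho(0)-\rho\|_{L^2}\|\varrho(0)\|_{L^2},
\]
which is $o(M)$ by Lemma \ref{mom}-(iii). This completes (\ref{b1}).

\step{3} In the same way,
\[
\E\sum_\cG m_xm_y^2\leq\sum_{u\neq v}\Pr(u,v\in V')\,2\rho\,\E\sum_yp_s(v-y)m_y^2\leq CH_\tau M .
\]
In the triple sum, the terms for which $X_x(s),X_y(s),X_z(s)$ are distinct contribute at
most $(2\rho)^2\rho\,\E|V'|^3\leq CH_\tau^2$. By Lemma \ref{flow}-(i) and (\ref{early}),
those with $X_z(s)=X_y(s)$ contribute at most $2\rho\,CH_s\,\E|V'|^2\leq CH_sH_\tau$. The
case $X_z(s)=X_x(s)$ is symmetric. This proves (\ref{b2}).
\end{proof}

\subsection{The debris can be neglected}
Fix $q>0$ and define, for $k\geq0$,
\[
\varphi(k)=M(1-e^{-qk/M}),\qquad\chi(k)=qk-\varphi(k).
\]
Both functions are nondecreasing and lie between $0$ and $qk$, and
$\chi'(k)\leq\min\{q,q^2k/M\}$.

Let $\theta_x$ be the indicator that none of the atoms initially at $x$ is struck during
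$[0,\tau]$. Given $m$, these variables are independent of each other and of the flow, and
\begin{equation}\label{theta}
\Pr(\theta_x=0\,|\,m)=1-e^{-\delta m_x/M}\leq\delta m_x/M .
\end{equation}
Put $\widehat m_z=\sum_{x\in V_z(\tau)}\theta_xm_x$. This is the configuration obtained by
deleting the struck clusters at time $0$ and moving the others along the flow.

\begin{lem}\label{debris}
$\E|\chi(m_0(\tau))-\chi(\widehat m_0)|\lesssim\delta^{3/2}$.
\end{lem}

\begin{proof}
\step{1} The atoms starting at $x$ stay together until their first explosion, so they are
all burnt or all intact. They are burnt if $\theta_x=0$. Set $m_x^*=m_x$ if they are burnt
although $\theta_x=1$, and $m_x^*=0$ otherwise. In the first case the struck atom came from
another site, so they are burnt by contact. Let $\check m_0$ be the number of intact atoms
at $0$ at time $\tau$. Then $\widehat m_0-\check m_0=\sum_{x\in V}m_x^*$, and Lemma
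\ref{count} gives
\begin{equation}\label{acc}
\E\sum_{x\in V}m^*_x\leq C\delta^2,\qquad\text{whence}\quad
\E|\chi(\widehat m_0)-\chi(\check m_0)|\leq C\delta^2 .
\end{equation}

\step{2} Let $I$ be the number of ordered pairs of intact atoms that start from different
sites and are at $0$ at time $\tau$. With $n_x=\sum_{y:(x,y)\in\cG}m_y$, we have
\[
I\geq\sum_\cG m_xm_y-2\sum_\cG(1-\theta_y)m_xm_y-2\sum_{x\in V}m_x^*n_x .
\]
By (\ref{theta}) and (\ref{b2}), $M^{-1}\E\sum_\cG(1-\theta_y)m_xm_y\lesssim\delta^2$. By
(\ref{b2}) again, $M^{-2}\E\sum_{x\in V}m_xn_x^2\lesssim\delta$. So (\ref{acc}) and the
Cauchy-Schwarz inequality give $M^{-1}\E\sum_{x\in V}m_x^*n_x\lesssim\delta^{3/2}$. With
(\ref{b1}), we obtain
\[
2a\rho\delta-\E I/M\lesssim\delta^{3/2}.
\]

\step{3} Let $J$ be the number of ordered pairs of distinct atoms at $0$ at time $\tau$, of
which at least one is burnt. The pairs counted by $I$ and by $J$ are different, and each of
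them has had a meeting. By Lemma \ref{count},
\[
\E I+\E J\leq B\leq(2a+o(1))\rho\delta M .
\]
The leading terms cancel with those of Step 2, and $\E J/M\lesssim\delta^{3/2}$. Finally,
\[
0\leq\chi(m_0(\tau))-\chi(\check m_0)\leq\frac{q^2}{2M}\big(m_0(\tau)^2-\check m_0^2\big)
\leq\frac{q^2}{2M}\big(J+m_0(\tau)\big).
\]
We conclude with (\ref{acc}), since $\E m_0(\tau)=\rho=o(M)$.
\end{proof}

\subsection{The local equation}
For a finite measure $\mu$ on $[0,\infty)$ with a first moment and for
${\rm Re}\,q\geq0$, set
\begin{gather*}
\ell(\mu,q)=\Big\la\mu,\frac{1-e^{-qx}}x\Big\ra,\qquad
U(\mu,q)=\Big\la\mu,\frac{qx-1+e^{-qx}}x\Big\ra,\\
Y(\mu,q)=\la\mu,qx-1+e^{-qx}\ra,\qquad D(\mu,q)=a\,\ell(\mu,q)^2-Y(\mu,q).
\end{gather*}
The integrands are extended by continuity at $x=0$. Equation (\ref{riccati}) says that
$D(\mu_*,q)=0$ for $q\geq0$, and hence for ${\rm Re}\,q\geq0$.

For $\varepsilon>0$ and $\sigma=\varepsilon T$, the {\it local mass distribution} is the
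random measure
\[
\mu^\varepsilon=\frac1\rho\sum_zp_\sigma(z)\,m_z\,\dirac_{m_z/M}.
\]
When the site is omitted, an expression such as $P_\sigma\chi(m)$ is evaluated at the
origin. Thus $P_\sigma\chi(m)=\rho U(\mu^\varepsilon,q)$ and
$P_\sigma\varphi(m)=\rho\ell(\mu^\varepsilon,q)$.

We write $\varphi_x=\varphi(m_x)$ and consider the random fields
$u_t(z)=\sum_xp_t(z-x)\varphi_x$, with the norm $\|u\|^2=N^{-1}\E\sum_zu(z)^2$. By Lemma
\ref{mom}-(iii), $\limsup\|u_{rT}\|\leq q\rho_0$ for each $r>0$. Define
$\omega_q(\varepsilon)\geq0$ by
\[
\omega_q(\varepsilon)^2=\sup_{r>0}\ \limsup\big(\|u_{rT}\|^2-\|u_{2\varepsilon T}\|^2\big).
\]

\begin{prop}\label{onestep}
For $q>0$ and $0<\delta<\min\{\varepsilon,1\}$,
\[
\limsup\E\big|P_\sigma\chi(m(\tau))-P_{\sigma+\tau}\chi(m)-\rho\delta D(\mu^\varepsilon,q)\big|
\leq C\delta\,\omega_q(\varepsilon)+C_\varepsilon\delta^{3/2}.
\]
\end{prop}

\begin{proof}
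By Lemma \ref{debris} and translation invariance, we may replace $m(\tau)$ by $\widehat m$.

\step{1} Put $v_x=\theta_x\varphi_x/M\in[0,1]$. Then
\[
\chi(\widehat m_0)=\sum_{x\in V}\theta_x\chi(m_x)
+M\Big[\sum_{x\in V}v_x-1+\prod_{x\in V}(1-v_x)\Big].
\]
The bracket is the mean of $(n-1)_+$, where $n$ is a sum of independent Bernoulli
variables with parameters $(v_x)_{x\in V}$. Since
$0\leq\binom n2-(n-1)_+\leq\binom n2\un_{\{n\geq3\}}$, it differs from
$\frac12\sum_\cP v_xv_y$ by at most
\[
\sum_\cP v_xv_y\min\Big\{1,\sum_{z\in V\setminus\{x,y\}}v_z\Big\}.
\]
We use $v_x\leq qm_x/M$, with (\ref{b1}) on $\cP\setminus\cG$ and (\ref{b2}) on $\cG$. The
same bounds and (\ref{theta}) allow us to replace $\theta_x\theta_y$ by $1$. Hence
\begin{equation}\label{expand}
\E\Big|\chi(\widehat m_0)-\sum_{x\in V}\theta_x\chi(m_x)
-\frac1{2M}\sum_\cP\varphi_x\varphi_y\Big|\lesssim\delta^2 .
\end{equation}

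\step{2} Condition on $m$. Given the flow, the variables $\chi(\widehat m_z)$ are
independent, because the sets $V_z(\tau)$ are disjoint. Their conditional means are
$\Psi(V_z(\tau))$ for a nondecreasing function $\Psi$. By Lemma \ref{flow}-(iii), they are
therefore negatively correlated given $m$, and
\[
\E\big[{\rm Var}(P_\sigma\chi(\widehat m)\,|\,m)\big]\leq q^2p_{2\sigma}(0)\,\E\widehat m_0^2
\leq Cp_{2\sigma}(0)\big(\E m_0^2+H_\tau\big)\to0 .
\]
So we may replace $P_\sigma\chi(\widehat m)$ by its conditional mean given $m$. By
(\ref{expand}), up to an error $\lesssim\delta^2$ in $L^1$, this mean equals
\begin{equation}\label{mean}
P_{\sigma+\tau}\big(e^{-\delta m/M}\chi(m)\big)+\frac Q{2M},\qquad
Q=\sum_{x\neq y}\varphi_x\varphi_y\,\E\big[p_\sigma(X_x(\tau))\un_{\{X_x(\tau)=X_y(\tau)\}}\big].
\end{equation}

\step{3} To compute the last expectation, take independent walks $S^x$ and $S^y$ from $x$ and
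$y$. Let $X_x=S^x$, and let $X_y$ follow $S^y$ until the walks meet. On the event that they
meet by time $\tau$, let $Z$ be the last site where they are together in $[0,\tau]$. If we
replace $p_\sigma(S^x_\tau)$ by $p_\sigma(Z)$, then by Lemma \ref{walk}-(i), $Q$ becomes
\[
Q'=\int P_\sigma K_t\;\nu_\tau(dt),\qquad
K_t(z)=\sum_{x\neq y}\varphi_x\varphi_y\,p_t(z-x)p_t(z-y).
\]
Both $Z$ and $S^x_\tau$ lie on the path of $S^x$ after the first meeting. By the strong
Markov property, their mean distance given that the walks meet is at most $C\sqrt\tau$. Also
$\E[\varphi_x\varphi_y]\leq C$ for $x\neq y$. Summing first over the translates of $(x,y)$
and using (\ref{grad}), we get
\[
\E|Q-Q'|\leq CH_\tau\sqrt{\tau/\sigma}=CH_\tau\sqrt{\delta/\varepsilon}.
\]

\step{4} We show that
\begin{equation}\label{twoblock}
\E\big|Q'/H_\tau-u_\sigma(0)^2\big|\lesssim\delta+\omega_q(\varepsilon).
\end{equation}
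For all $t$, $\E K_t(0)=\sum_{z\neq0}p_{2t}(z)\E[\varphi_0\varphi_z]\leq C$. Since
$\nu_\tau([0,s])\leq\delta H_\tau$, the times $t\leq s$ give an error at most $C\delta$.
Uniformly in $t\in[s,\tau]$,
\[
\E|u_t(0)^2-K_t(0)|=p_{2t}(0)\E\varphi_0^2\leq CMp_{2s}(0)\to0 .
\]
We now diagonalize $\Delta$ and use $(\alpha-\beta)^2\leq\alpha^2-\beta^2$ for
$0\leq\beta\leq\alpha$. For $t\in[s,\tau]$ this gives
$\|u_t-u_\sigma\|^2\leq\|u_s\|^2-\|u_{2\sigma}\|^2$. Moreover,
\[
\sum_zp_\sigma(z)\E\big[(u_\sigma(z)-u_\sigma(0))^2\big]
=2\big(\|u_\sigma\|^2-\|u_{3\sigma/2}\|^2\big)\leq2\big(\|u_s\|^2-\|u_{2\sigma}\|^2\big).
\]
By the Cauchy-Schwarz inequality, we can thus replace $P_\sigma(u_t^2)$ by
$P_\sigma(u_\sigma^2)$, and then by $u_\sigma(0)^2$, with an error
$\lesssim\omega_q(\varepsilon)$ in $L^1$. This proves (\ref{twoblock}).

Since $H_\tau/(2M)\sim a\delta/\rho$, Steps 3 and 4 show that $Q/(2M)$ equals
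$\rho\delta a\,\ell(\mu^\varepsilon,q)^2$, up to an error of the announced size.

\step{5} It remains to treat the first term of (\ref{mean}). Replacing $e^{-\delta m/M}$ by
$1-\delta m/M$ costs at most $q\delta^2\E m_0^3/M^2\leq C\delta^2$ in $L^1$. By
(\ref{grad}) and Lemma \ref{mom}-(ii),
\[
\delta\,\E\big|(P_{\sigma+\tau}-P_\sigma)(m\chi(m)/M)\big|\leq C\delta\sqrt{\delta/\varepsilon}.
\]
Finally, $P_\sigma(m\chi(m)/M)=\rho Y(\mu^\varepsilon,q)$.
\end{proof}

\section{Convergence to the Airy profile}\label{s6}

We first characterize $\mu_*$ among {\it random} probability measures.

\begin{lem}\label{rigid}
Let $\mu$ be a random probability measure on $[0,\infty)$ with $\E\la\mu,x^2\ra<\infty$.
Assume that for all finite families of $q_j>0$ and $\alpha_j\in\rr$, the variables
$U=\sum_j\alpha_jU(\mu,q_j)$ and $D=\sum_j\alpha_jD(\mu,q_j)$ satisfy
\begin{equation}\label{ineq}
\E D=0\qquad\text{and}\qquad\E[UD]\geq0 .
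\end{equation}
Then $\mu=\mu_*$ almost surely.
\end{lem}

\begin{proof}
\step{1} We claim that for all complex $q$ with ${\rm Re}\,q\geq0$,
\begin{equation}\label{cplx}
\E D(\mu,q)=0\qquad\text{and}\qquad\E\,{\rm Re}\big[U(\mu,q)\overline{D(\mu,q)}\big]\geq0 .
\end{equation}
Separating real and imaginary parts in (\ref{ineq}), we see that $\E D=0$ and
$\E\,{\rm Re}[U\overline D]\geq0$ for complex coefficients $\alpha_j$. If
${\rm Re}\,q>0$, then $q$ lies in a disc $\{z:|z-q_0|<q_0\}$ with $q_0>0$. Expand in a
Taylor series at $q_0$, and approximate the derivatives by real finite differences. This
shows that $f(q)$ is a limit of combinations $\sum_j\alpha_jf(q_j)$ with $q_j>0$, uniformly
over holomorphic functions $f$ bounded by $1$ on the disc. On this disc,
$|U(\mu,\cdot)|\leq C$ and $|D(\mu,\cdot)|\leq C(1+\la\mu,x\ra)$. This gives (\ref{cplx})
for ${\rm Re}\,q>0$, and dominated convergence extends it to the imaginary axis.

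\step{2} For $\xi\in\rr$, put $W(\xi)=U(\mu,i\xi)-U(\mu_*,i\xi)$ and
$Z(\xi)=Y(\mu,i\xi)-Y(\mu_*,i\xi)$. For probability measures we have
$U(\cdot,q)=q-\ell(\cdot,q)$. Since $D(\mu_*,i\xi)=0$, it follows that
\[
D(\mu,i\xi)=-a\big(\ell(\mu,i\xi)+\ell(\mu_*,i\xi)\big)W(\xi)-Z(\xi).
\]
By (\ref{cplx}), $\E\,{\rm Re}[W(\xi)\overline{D(\mu,i\xi)}]\geq0$. Also
${\rm Re}\,\ell(\mu,i\xi)=\la\mu,(1-\cos\xi x)/x\ra\geq0$. Therefore
\begin{equation}\label{key}
a\,{\rm Re}\,\ell(\mu_*,i\xi)\;\E|W(\xi)|^2\leq-\E\,{\rm Re}\big[W(\xi)\overline{Z(\xi)}\big].
\end{equation}

\step{3} For $y>0$, let
\[
v(y)=\la\mu-\mu_*,(1-y/x)_+\ra,\qquad w(y)=\la\mu-\mu_*,(x-y)_+\ra,
\]
the integrands being $0$ at $x=0$. Since
$qx-1+e^{-qx}=q^2\int_0^\infty e^{-qy}(x-y)_+dy$, the functions $-W(\xi)/\xi^2$ and
$-Z(\xi)/\xi^2$ are the Fourier transforms of $v$ and $w$. By the inequalities of Minkowski
and H\"older,
\[
\|v\|_2\|w\|_2\leq\la\mu+\mu_*,x^{1/2}\ra\la\mu+\mu_*,x^{3/2}\ra\leq2\la\mu+\mu_*,x^2\ra,
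\]
which has finite mean. This justifies the use of Fubini's theorem below. Next,
\[
w(y)=yv(y)+2\int_y^\infty v,
\]
because $x-y=y(1-y/x)+(x-y)^2/x$. Plancherel's formula thus gives
\[
\frac1{2\pi}\int_\rr{\rm Re}\big[W(\xi)\overline{Z(\xi)}\big]\frac{d\xi}{\xi^4}
=\int_0^\infty vw=\int_0^\infty yv(y)^2dy+\Big(\int_0^\infty v\Big)^2\geq0 .
\]
Integrate (\ref{key}) against $\xi^{-4}d\xi$. Since ${\rm Re}\,\ell(\mu_*,i\xi)>0$ for
$\xi\neq0$, we find that $W\equiv0$ almost surely. Differentiating in $\xi$, we see that
$\mu$ and $\mu_*$ have the same characteristic function.
\end{proof}

Let $\cM$ be the space of finite measures $\mu$ on $[0,\infty)$ with a first moment,
equipped with the weak convergence of $(1+x)\mu(dx)$. The functionals $\ell$, $U$ and $D$
are continuous on $\cM$, and the sets $\{\mu:\la\mu,1+x^2\ra\leq A\}$ are compact.

\begin{prop}\label{local}
For every rational $\varepsilon>0$, $\mu^\varepsilon\to\mu_*$ in probability in $\cM$.
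\end{prop}

\begin{proof}
\step{1} By Lemma \ref{mom}, $\la\mu^\varepsilon,1\ra\to1$ in $L^2$ and
$\limsup\E\la\mu^\varepsilon,x^2\ra\leq2a$. So $\mu^\varepsilon$ is tight, and
$\ell(\mu^\varepsilon,q)^2$ is uniformly integrable for $q>0$. So is
$D(\mu^\varepsilon,q)$, because
$\la\mu^\varepsilon,x\ra\leq\la\mu^\varepsilon,1\ra^{1/2}\la\mu^\varepsilon,x^2\ra^{1/2}$ is
bounded in $L^{4/3}$.

From any subsequence, extract a further one along which $\mu^\varepsilon$ converges in law
to some $\mu^\varepsilon_\infty$, for all rational $\varepsilon>0$. We work along this
subsequence, and it suffices to show that $\mu^\varepsilon_\infty=\mu_*$. Each
$\mu_\infty^\varepsilon$ is a random probability measure with
$\E\la\mu^\varepsilon_\infty,x^2\ra\leq2a$. For $q>0$, the quantity
\[
\beta_q(\varepsilon)=\lim\|u_{\varepsilon T}\|^2=\rho_0^2\,\E\big[\ell(\mu^\varepsilon_\infty,q)^2\big]
\]
is bounded and nonincreasing in $\varepsilon$. Hence
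$\omega_q(\varepsilon)^2=\beta_q(0+)-\beta_q(2\varepsilon)$ tends to $0$ as
$\varepsilon\to0$.

\step{2} Fix finite families of $q_j>0$ and $\alpha_j\in\rr$, and write $U(\mu)$ and $D(\mu)$
for the corresponding combinations. Let $F$ be a convex $C^2$ function with $F'$ and $F''$
bounded. We claim that
\begin{equation}\label{energy}
\E\big[F'(U(\mu^\varepsilon_\infty))D(\mu^\varepsilon_\infty)\big]\geq-C\omega(\varepsilon),
\qquad\text{where }\omega=\sum_j\omega_{q_j}.
\end{equation}
Let $U_0=U(\mu^\varepsilon)$ and $D_0=D(\mu^\varepsilon)$. Let $U_\tau$ be defined like $U_0$,
with $m(\tau)$ in place of $m$. Let $\widetilde U$ be the average of the spatial translates of
$U_0$ with weights $p_\tau$. By Jensen's inequality, translation invariance and stationarity,
\[
\E F(\widetilde U)\leq\E F(U_0)=\E F(U_\tau).
\]
Since $F$ is Lipschitz and convex, it follows that
\[
0\leq\E\big[F(U_\tau)-F(\widetilde U)\big]
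\leq\delta\,\E\big[D_0F'(\widetilde U+\delta D_0)\big]+C\,\E|U_\tau-\widetilde U-\delta D_0| .
\]
By Proposition \ref{onestep}, the upper limit of the last term is at most
$C\delta\omega(\varepsilon)+C_\varepsilon\delta^{3/2}$. By (\ref{grad}),
$\E|\widetilde U+\delta D_0-U_0|\leq C_\varepsilon\sqrt\delta$. Since $D_0$ is uniformly
integrable and $F'$ is bounded and Lipschitz, replacing $F'(\widetilde U+\delta D_0)$ by
$F'(U_0)$ changes the expectation by an amount that tends to $0$ with $\delta$, uniformly
along the sequence. Divide by $\delta$, take the limit along the sequence, and let
$\delta\to0$. This proves (\ref{energy}).

\step{3} Choose rationals $\varepsilon_i\to0$ such that $\mu_\infty^{\varepsilon_i}$ converges
in law in $\cM$ to some $\mu$. This is a random probability measure with
$\E\la\mu,x^2\ra\leq2a$. The variables $D(\mu_\infty^{\varepsilon_i})$ are bounded in $L^2$,
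so (\ref{energy}) gives $\E[F'(U(\mu))D(\mu)]\geq0$. We take first $F(u)=\pm u$, and then
$F(u)=u^2/2$ on the bounded range of $U(\mu)$. We obtain (\ref{ineq}), and $\mu=\mu_*$ by
Lemma \ref{rigid}.

\step{4} For $q>0$, the mean of $\ell(\mu^\varepsilon_\infty,q)$ does not depend on
$\varepsilon$, and its second moment is nonincreasing in $\varepsilon$. By Step 3, the mean is
$\ell_*(q)$ and the variance tends to $0$ along $(\varepsilon_i)$. So the variance vanishes for
every $\varepsilon$. Thus $\ell(\mu^\varepsilon_\infty,\cdot)=\ell_*$ almost surely, and
differentiating in $q$ gives $\mu^\varepsilon_\infty=\mu_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}-(i)]
If $\phi$ is bounded, then $\la\mu^1,\phi\ra\to\la\mu_*,\phi\ra$ in $L^1$, by Proposition
\ref{local} and the $L^2$ bound on $\la\mu^1,1\ra$. The quantity in the statement is the
average of the $N$ translates of $\la\mu^1,\phi\ra$, so it has the same limit in $L^1$.
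Furthermore,
\[
\limsup\E\la\mu^1,x^2\ra\leq2a=\la\mu_*,x^2\ra .
\]
Hence $x^2$ is uniformly integrable under the mean measures $\E\mu^1$, and the convergence
extends to $\phi$ with quadratic growth. For the last claims, take $\phi(y)=y$ and
$\phi(y)=y^2$, and approximate $y^{-1}\un_{\{y\geq x\}}$ from above and below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}-(ii)]
Let $f\geq0$ be a Lipschitz function on $\rr^d\times[0,\infty)$ with compact support in
$\rr^d\times[x_0,\infty)$, where $x_0>0$. Put $\bar f(z,k)=f(z/R,k/M)$. This function
vanishes unless $z$ belongs to a set of at most $CM$ sites. Fix a rational
$\delta\in(0,1)$, put $\tau=\delta T$, and consider
\[
A_1=\sum_z\bar f(z,m_z(\tau)),\qquad A_2=\sum_x\bar f(X_x(\tau),m_x),\qquad
A_3=\sum_x\bar f(S^x_\tau,m_x),
\]
where the $S^x$ are independent walks started at the sites $x$, independent of $m$. By
stationarity, we have to show that
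\[
\E e^{-A_1}\to\exp\Big(-\iint(1-e^{-f(z,x)})\,dz\,c(x)dx\Big).
\]

\step{1} Write $A_1$ and $A_2$ as sums over atoms of $\bar f(z,k)/k$. This function is bounded
by $C/M$ and is $(C/M^2)$-Lipschitz in $k$. By Lemma \ref{count}, the burnt atoms contribute at
most $C\delta$ to the mean of each sum. An intact atom has the same position in both sums, and
the mass of its cluster has increased by at most its number of meetings. Therefore
$\E|A_1-A_2|\leq C\delta+CB/M\leq C\delta$.

\step{2} Only the sites with $m_x\geq x_0M$ matter in $A_2$. Given $m$, we build the coalescing
paths issued from these sites out of the walks $S^x$. At each coalescence we keep the walk that
comes first in a uniformly random order, which preserves translation invariance. Then $X_x=S^x$
on $[0,\tau]$ unless $S^x$ meets another of these walks. By Lemma \ref{mom}-(i), the density of
such sites $x$ is at most $CH_\tau/(x_0M)^2$. Hence
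$\E|A_2-A_3|\leq CH_\tau/M\lesssim\delta$ in this coupling.

\step{3} We have $\E[e^{-A_3}|\,m]=\prod_x(1-v_x)$, where
$v_x=\sum_zp_\tau(z-x)(1-e^{-\bar f(z,m_x)})$. Here $\max_xv_x\leq CMp_\tau(0)\to0$. Denote by
$\mu^\delta_z$ the local mass distribution around the site $z$. Then
\[
\sum_xv_x=\frac1{R^d}\sum_z\int\frac{1-e^{-f(z/R,y)}}y\,\mu^\delta_z(dy).
\]
The integrands are uniformly bounded and uniformly Lipschitz in $y$, and each $\mu_z^\delta$ has
the law of $\mu^\delta$. By Proposition \ref{local}, and since $R\to\infty$ and
$L/R\to\infty$, this Riemann sum converges in $L^1$ to $\iint(1-e^{-f})\,dz\,c(x)dx$. So
$\E e^{-A_3}$ has the required limit. We conclude by Steps 1 and 2, letting $\delta\to0$.
\end{proof}

\section{The power law and the one-dimensional case}\label{s7}

If $V_0(\tau)$ is empty, all the atoms at $0$ at time $\tau$ are burnt. Hence, in every
dimension and for all $k,\tau>0$, Lemma \ref{count} gives
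\begin{equation}\label{upper}
\E[m_0\wedge k]\leq k\Pr(V_0(\tau)\neq\emptyset)+\lambda\tau\,\E m_0^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{power}]
Here $T$ and $M$ are of the same order. For $k\in[M^{2/d},M]$, we take $\delta=\sqrt{k/M}$ and
$\tau=\delta T$. All constants are uniform in $k$.

\step{1} By (\ref{upper}) and Lemmas \ref{flow}-(iv) and \ref{mom}-(ii),
\begin{equation}\label{up}
\E[m_0\wedge k]\leq C(k/\tau+k/N+\delta)\leq C\sqrt{k/M}.
\end{equation}
The upper bound of the theorem follows by Markov's inequality.

\step{2} Call $x$ a {\it source} if $M\leq m_x\leq2M$ and $\theta_x=0$. By Theorem \ref{main}
and (\ref{theta}), the density of atoms starting at a source lies between $\kappa\delta$ and
$2\rho\delta$. Let $K>2$. Such an atom is {\it selected} if it takes part in exactly one
explosion during $[0,\tau]$, and if the exploding cluster has mass at most $KM$.

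If the first explosion of such an atom has mass larger than $KM$, the atom has had at least
$(K-2)M$ meetings. If it takes part in a second explosion, it is either struck itself or burnt
by contact. By Lemma \ref{count}, the density of atoms that start at a source and are not
selected is thus at most
\[
\frac{C\delta}{K-2}+\frac{\rho\delta}M+C\delta^2 .
\]
Let $n_0\leq m_0(\tau)$ be the number of selected atoms at $0$ at time $\tau$. We can fix $K$
and $\delta_0>0$ such that $\E n_0\geq\kappa\delta/2$ whenever $\delta\leq\delta_0$.

\step{3} We show that $\E n_0^2\leq C\delta k$. We condition on $m$ and on all the strikes.
This determines the sources, and does not affect the arrows or the scattering walks.

The ordered pairs of distinct atoms from the same source have density at most $C\delta M$. Two
such atoms share their first explosion, which has some mass $j\geq M$. Just after it, the
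difference of their positions has law $p_{2\zeta_j}$. By Lemma \ref{walk}-(i) and (\ref{heat}),
the probability that both are selected and end on the same site is at most
\[
\sup_{j\geq M}\sum_zp_{2\zeta_j}(z)h_\tau(z)=\sup_{j\geq M}\int p_{2\zeta_j+2t}(0)\nu_\tau(dt)
\leq C\Big(M^{2/d-1}+\frac\tau N\Big)\leq\frac{Ck}M .
\]
These pairs contribute at most $C\delta k$.

Now take two atoms from distinct sources $x$ and $y$. Until they share a site, the difference of
their positions is a walk of rate $2$, into which a scattering walk is inserted whenever one of
them is burnt. Concatenating these pieces gives a simple random walk of rate $1$. If both atoms
are selected, its total duration is at most $2\tau+2(KM)^{2/d}\leq4\tau$, because
$\tau\geq\kappa M^{1/2+1/d}$ and $d\geq3$. So the probability that both are selected and end on
the same site is at most $h_{2\tau}(x-y)$. By (\ref{theta}) and Lemma \ref{mom}-(i), these pairs
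contribute at most $C\delta^2H_{2\tau}\leq C\delta^3M=C\delta k$. Finally, the diagonal
contributes $\E n_0\leq2\rho\delta$.

\step{4} For $A\geq1$, we have $A(n_0\wedge k)\geq n_0\wedge(Ak)\geq n_0-n_0^2/(Ak)$. Taking $A$
large, we deduce from Steps 2 and 3 that
\[
\E[m_0\wedge k]\geq\kappa\sqrt{k/M}\qquad\text{for }M^{2/d}\leq k\leq\delta_0^2M .
\]
We combine this with (\ref{up}). For a large enough constant $A'$ and
$M^{2/d}\leq k\leq\delta_0^2M/A'$,
\[
A'k\Pr(m_0\geq k)\geq\E[m_0\wedge(A'k)]-\E[m_0\wedge k]
\geq(\kappa\sqrt{A'}-C)\sqrt{k/M}\geq\sqrt{k/M}.
\]
For the remaining values of $k\leq M$, we use
$\Pr(m_0\geq k)\geq\Pr(m_0\geq M)\geq\kappa/M$, which follows from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}]
Here $\bar\zeta_k=bk^2$ and $r_k(0)=g(bk^2)\sim k\sqrt{2b/\pi}$. For every $\eta>0$, Lemma
\ref{pair} gives
\[
\big(\sqrt{2b/\pi}-2\rho b-\eta\big)\lambda\,\E m_0^4\leq2\rho^2+C_\eta\lambda .
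\]
Since $2\pi b\rho_0^2<1$, the first factor is bounded away from $0$ for small $\eta$. Hence
$\E m_0^4\leq CM_1^3$, and $\E m_0^2\leq CM_1$ by H\"older's inequality.

For $x\in(0,1]$, apply (\ref{upper}) with $k=xM_1$ and $\tau=x^{2/3}M_1^2$. By Lemma
\ref{flow}-(iv),
\[
\E\big[m_0\un_{\{m_0\leq xM_1\}}\big]\leq xM_1\Big(\frac C{\sqrt\tau}+\frac1L\Big)
+C\lambda\tau M_1\leq Cx^{2/3}.
\]
The two bounds give tightness in $(0,\infty)$, and show that every limit point gives mass
$O(x^{2/3})$ to $[0,x]$ as $x\to0$. This excludes all dilations of $\mu_*$, because
$\mu_*([0,x])\sim a^{-1}\sqrt{x/\pi}$.
\end{proof}

\end{document}
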